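\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Alloc}{\operatorname{Alloc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\defeq}{\triangleq}

\title{A Recourse Dichotomy for Online Fractional Allocation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much an online algorithm must change a fractional allocation to keep it exactly feasible. There are $n$ clients, who arrive one at a time. Each needs one unit spread over at most $d$ options, and the allocation must stay in a packing polytope. For matroid polytopes, amortized \emph{recourse} $O(\log^2 n)$ suffices (Buchbinder, Gupta, Hathcock, Karlin, and Sarkar, SODA 2024). Those authors asked whether matroids can be replaced by broader packing constraints.

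We answer this question with a dichotomy. Let $\Gamma$ be any set of packing polytopes, used as resource types, and let options have arbitrary sizes. Then
\begin{itemize}
\item either a deterministic algorithm achieves amortized recourse $O(\log^3 n+\log n\log d)$, with no resource augmentation and no dependence on the sizes;
\item or every randomized algorithm needs amortized recourse $n^{1/2-o(1)}$ already for $d=2$, and this exponent is optimal.
\end{itemize}
The dividing line is the \emph{substitutes} property: the first case occurs precisely when every polytope in $\Gamma$ has a submodular support function. It covers unrelated machines, laminar budgets, and polymatroids with arbitrary item sizes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In an online allocation problem, clients arrive one after another and must be served from a limited pool of resources. An algorithm that never revises its decisions may be unable to serve a new client even though all clients could be served together. One therefore allows earlier clients to be moved and counts the moves, a quantity known as \emph{recourse}. For bipartite matching this model goes back to Grove, Kao, Krishnan, and Vitter~\cite{GKKV95}, who showed that $\Omega(\log n)$ moves per client may be needed when there are $n$ clients.

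After progress in~\cite{CDKL09,BLSZ14}, Bernstein, Holm, and Rotenberg~\cite{BHR19} proved that $O(\log^2 n)$ moves per client always suffice. Buchbinder, Gupta, Hathcock, Karlin, and Sarkar~\cite{BGHKS24} obtained the same bound when the resources are described by an arbitrary matroid.

\medskip
\noindent\textbf{Recourse under packing constraints.}\,\,
Matroids cannot express that a job has different sizes on different machines, or that two uses of a resource share a cost. Such requirements are described by a \emph{packing polytope}, a down-closed polytope in the nonnegative orthant. Each client then spreads one unit fractionally over its options, and recourse is the total $\ell_1$ movement of the allocation.

Known algorithms for such constraints rely on \emph{resource augmentation}: they may exceed the capacities by a factor $1+\varepsilon$. With this allowance, amortized recourse $O(1/\varepsilon)$ is achievable for unrelated machines~\cite{KLS23}, and there are bounds for general packing constraints that also grow at least linearly in $1/\varepsilon$~\cite{BBLS23}. These guarantees say nothing at $\varepsilon=0$, which is the setting of~\cite{BHR19,BGHKS24}. In their closing remarks, Buchbinder et al.~\cite[Section~4]{BGHKS24} ask whether, in the fractional case, their matroid constraint can be generalized to broader sets of packing constraints. We address this question in the following form:

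\begin{center}
\emph{Which packing constraints can be maintained exactly with polylogarithmic recourse?}
\end{center}

\subsection{Our Results}

A \emph{resource language} $\Gamma$ is a set of packing polytopes. An instance of $\Alloc(\Gamma)$ has any number of resources, each with a type in $\Gamma$. Each option uses one coordinate of one resource and has an arbitrary positive size. For example, $\Gamma=\{[0,1]\}$ gives fractional scheduling on unrelated machines. Throughout, $n\ge2$ bounds the number of clients, $d\ge2$ bounds the number of options per client, and it is promised that all clients can be served.

Our classification is in terms of the support function $h_Q(y)=\max_{x\in Q}\ip{y}{x}$. We say that $Q$ has the \emph{substitutes property} if $h_Q$ is submodular on the nonnegative orthant. In economic terms, raising the price of one coordinate never makes the resource supply more of another.

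\begin{theorem}[Dichotomy for recourse, informal]\label{thm:intro-dichotomy}
For every resource language $\Gamma$:
\begin{itemize}
\item if every member of $\Gamma$ has the substitutes property, then $\Alloc(\Gamma)$ has a deterministic algorithm with amortized recourse $O(\log^3n+\log n\log d)$;
\item otherwise, every randomized algorithm for $\Alloc(\Gamma)$ has amortized recourse $\Omega_\Gamma(\sqrt n/\log^{7/2}n)$ on arbitrarily large instances with $d=2$.
\end{itemize}
\end{theorem}

See Theorem~\ref{thm:dichotomy} for the precise version. The algorithm does not need the constraint to split into small resources.

\begin{theorem}[Upper bound for substitutes, informal]\label{thm:intro-upper}
Every packing polytope with the substitutes property admits amortized recourse $O(\log^3n+\log n\log d)$. With resource augmentation $1+\varepsilon$, it admits amortized recourse $O(\log n\log(nd/\varepsilon))$.
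\end{theorem}

This is made precise in Theorem~\ref{thm:upper}. It applies to every polytope of the form
\begin{equation}\label{eq:scaled}
\Bigl\{x\ge0:\ \sum_{e\in T}p_ex_e\le f(T)\ \text{ for all sets }T\Bigr\},
\end{equation}
where $f$ is a monotone submodular function with $f(\varnothing)=0$ and the sizes $p_e>0$ are arbitrary. To our knowledge, no polylogarithmic bound without augmentation was known even for unrelated machines. With augmentation, the dependence on $\varepsilon$ is exponentially better than in~\cite{KLS23}, at the price of logarithmic factors in $n$ and $d$.

\begin{remark}[Scope]
We bound recourse only. The algorithm solves convex programs over the part of the polytope revealed so far, and we do not analyze its running time. The lower bound holds against an oblivious adversary and for algorithms with unlimited computation. For matroids, the bound of~\cite{BGHKS24} remains better than ours and applies to integral solutions.
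\end{remark}

Two simple bounds, proved in Section~\ref{sec:tight}, complete the picture:
\begin{itemize}
\item every packing polytope admits amortized recourse $O(\sqrt{n\log d})$, so the exponent $1/2$ in Theorem~\ref{thm:intro-dichotomy} is optimal;
\item unrelated machines require amortized recourse $\Omega(\log d)$ when $d\le2^{n/2}$, so some dependence on $d$ is unavoidable, in contrast with matroids.
\end{itemize}

\subsection{Technical Overview}

Both directions are proved through prices.
\begin{itemize}
\item \textbf{Upper bound:} An expensive round is certified by a vector of dual prices. Submodularity lets us merge all these certificates into a single nondecreasing vector, and we charge recourse to its growth.
\item \textbf{Lower bound:} A failure of submodularity yields a gadget that ties one price to the average of two others. A network of these gadgets computes the Walsh--Hadamard transform, and each new client then constrains one Fourier coefficient of the allocation.
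\end{itemize}

\subsubsection{Upper Bound}
The algorithm keeps a \emph{record} price vector $z$. Its \emph{slack} is the value of the resources at prices $z$ minus the least amount the clients must spend. Feasibility keeps the slack nonnegative. If a round has dual prices $y$, we replace $z$ by the coordinatewise maximum of $z$ and $y/\lambda$, for a scale $\lambda\in[1,2]$. By submodularity, the slack drops by at least half the cost of the round, up to a \emph{loss} for each client. It remains to bound the losses, which we do differently according to a client's record price.

\smallskip
\noindent\textbf{Moderate prices.} Such a client loses at most $2$ in a round, and only if its price under $y/\lambda$ comes close to its record or exceeds it. We choose $\lambda$ by ball growing, so that half of the losing clients see their record rise by a factor $1+\Omega(1/\log n)$. This plays the role of the expansion lemmas of~\cite{BHR19,BGHKS24}.

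\smallskip
\noindent\textbf{Low prices.} Sizes create a difficulty that matroids do not have. Suppose that many tiny jobs fit on any one machine. If they are kept together, a single large job can evict all of them, and this can be repeated. Thus moving to a nearest feasible point can cost $\Omega(n^2)$ in total. We spread cheap clients over their options with an entropy term. Their losses are then bounded by the increments of a soft minimum of $z$, and these telescope.

\smallskip
\noindent\textbf{High prices.} With arbitrary sizes, prices can grow without bound. We show that a client can be confined, permanently and without harming future feasibility, to any largest bundle that it could currently receive. For a very expensive client this bundle has mass at most $1+1/n$, so the client hardly moves again. This step is in the spirit of variable fixing in strongly polynomial algorithms~\cite{Tardos85}.

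\subsubsection{Lower Bound}
A polytope without the substitutes property has an edge, with a positive normal vector, along which two coordinates increase together. Near this edge the resource can shift load from one machine to two others in fixed proportions. It can also do other things, but we show that these never help when the three machines have nearly equal prices. Chaining copies widens the admissible range of prices.

We connect the resulting gadgets in a butterfly network. It realizes, inside $\Alloc(\Gamma)$, the Hadamard-type instance that is hard for chasing nested convex bodies~\cite{FL93,BKLLS20}. The dual certificates are chosen so that prices at each gadget differ by only a logarithmic factor, which keeps the instance nearly linear in size.

\subsection{Related Work}

\subsubsection{Online Matching and Load Balancing with Recourse}
The analysis of shortest augmenting paths in~\cite{BHR19} was recast in terms of market equilibrium prices in~\cite{BGHKS24}, and our use of monotone prices follows that point of view. Balig\'acs et al.~\cite{BBPSZ26} showed that the bound of~\cite{BHR19} is tight if an adversary may replace the matching between arrivals. Load balancing and flows with resource augmentation are studied in~\cite{GKS14,KLS23}.

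\subsubsection{Chasing Convex Bodies}
Our problem is a structured case of convex body chasing~\cite{FL93}, for which polynomial lower bounds hold even when the bodies are nested~\cite{BKLLS20}. Bhattacharya, Buchbinder, Levin, and Saranurak~\cite{BBLS23} avoid these bounds for packing and covering constraints by using resource augmentation. Entropy regularization is a standard way to control movement in such problems~\cite{BCN14}.

\subsubsection{Substitutes}
The gross substitutes condition was introduced to matching markets by Kelso and Crawford~\cite{KC82}, and its expression through submodularity in prices appears in~\cite{AM02}. Fujishige et al.~\cite{FMTK04} relate submodular support functions to polyhedra whose edge directions have at most two nonzero coordinates. Comparing two optimization problems through the maximum and minimum of their solutions is a method of Topkis~\cite{Topkis78}. Our dichotomy resembles the theorem of Gul and Stacchetti~\cite{GS99} that gross substitutes form a maximal domain for the existence of Walrasian equilibria.

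\section{Preliminaries and Notation}

For vectors $y$ and $z$, we write $y\vee z$ and $y\wedge z$ for the coordinatewise maximum and minimum. The all-ones vector is $\one$, and $\one_a$ is the $a$th unit vector. A function $h$ on $\R_{\ge0}^k$ is \emph{submodular} if
\[
h(y\vee z)+h(y\wedge z)\le h(y)+h(z)\qquad\text{for all }y,z\ge0,
\]
and \emph{supermodular} if $-h$ is submodular.

\subsection{Online Fractional Allocation}

A \emph{packing polytope} is a nonempty polytope $P\subseteq\R_{\ge0}^E$ such that $0\le x'\le x\in P$ implies $x'\in P$.

An \emph{instance} consists of such a polytope and a partition of $E$ into the option sets $E_1,\dots,E_n$ of the clients, where $d_j\defeq|E_j|\le d$. For $x\in\R^E$ and a client $j$, let $x_j$ be the restriction of $x$ to $E_j$. Let $\Delta_j$ be the probability simplex on $E_j$. The instance is \emph{feasible} if some $x\in P$ has $x_j\in\Delta_j$ for all $j$.

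\begin{definition}[Online algorithms and recourse]
An online algorithm is given $n$ and $d$. In round $t$ it learns $E_t$ and the set of points of $P$ supported on $E_1\cup\dots\cup E_t$. On a feasible instance it must output such a point $x^t$ with $x^t_j\in\Delta_j$ for all $j\le t$. Its \emph{recourse} is $\sum_{t=1}^n\|x^t-x^{t-1}\|_1$, where $x^0=0$, and its \emph{amortized recourse} is this sum divided by $n$.
\end{definition}

\begin{definition}[Resource languages]
A \emph{resource language} $\Gamma$ is a nonempty set of packing polytopes. An instance of $\Alloc(\Gamma)$ has finitely many \emph{resources}. A resource has a type $Q\in\Gamma$ and one \emph{port} for each coordinate of $Q$. Every option $e$ has a size $p_e>0$ and is attached to one port of one resource. The \emph{load} of a port is the sum of $p_ex_e$ over the options attached to it. The polytope $P$ consists of those $x\ge0$ for which the load vector of every resource lies in its type.
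\end{definition}

A \emph{machine} is a resource that imposes only an upper bound on a single load.

\subsection{The Substitutes Property}

The \emph{support function} of a packing polytope $P$ is $h_P(y)\defeq\max_{x\in P}\ip yx$, considered for $y\ge0$. It is nondecreasing and positively homogeneous. If $y$ vanishes on the unrevealed options, then $h_P(y)$ depends only on the revealed part of $P$.

\begin{definition}[Substitutes]
A packing polytope $P$ has the \emph{substitutes property} if $h_P$ is submodular.
\end{definition}

By the greedy algorithm for polymatroids, the polytope~\eqref{eq:scaled} has support function $\int_0^\infty f(\{e:y_e/p_e>\theta\})\,d\theta$. The integrand is submodular in $y$ for each $\theta$, so this polytope has the substitutes property.

\begin{lemma}\label{lem:language}
If every member of $\Gamma$ has the substitutes property, then so does the polytope of every instance of $\Alloc(\Gamma)$.
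\end{lemma}

\begin{proof}
The function $h_P(y)$ is a sum over resources. A resource of type $Q$ contributes $h_Q(\hat y)$, where $\hat y_i$ is the maximum of $y_e/p_e$ over the options at port $i$, or $0$ if there are none. We have $\widehat{y\vee z}=\hat y\vee\hat z$ and $\widehat{y\wedge z}\le\hat y\wedge\hat z$. Since $h_Q$ is nondecreasing and submodular, each contribution is submodular.
\end{proof}

\subsection{Capped Simplices and Entropy}

A \emph{capped simplex} of client $j$ is a nonempty set $K_j=\{\xi\in\Delta_j:\xi\le b\}$. Taking $b=\one$ gives $\Delta_j$, and taking $b\in\Delta_j$ gives a single point. Given $K_j$, the \emph{price of client $j$} under $y\in\R^E_{\ge0}$ is
\[
\mu_j(y)\defeq\min_{\xi\in K_j}\ip{y_j}{\xi}.
\]
When $K_j=\Delta_j$, this is $\min_{e\in E_j}y_e$.

\begin{lemma}\label{lem:mu}
The function $\mu_j$ is nondecreasing, positively homogeneous, and supermodular.
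\end{lemma}

\begin{proof}
The first two properties are clear. Filling the cheapest options first gives
\[
\mu_j(y)=\int_0^\infty\Bigl(1-\sum_{e\in E_j:\,y_e\le\theta}b_e\Bigr)^+d\theta .
\]
The sublevel sets of $y\vee z$ and $y\wedge z$ are the intersection and the union of those of $y$ and $z$. The set function $T\mapsto(1-\sum_{e\in T}b_e)^+$ is a convex function of a nonnegative additive function, and hence is supermodular.
\end{proof}

For $\xi\in\Delta_j$ and $y\in\R^E$, define
\[
R_j(\xi)\defeq\sum_{e\in E_j}\xi_e\ln(d_j\xi_e)\in[0,\ln d],
\qquad
s_j(y)\defeq-\ln\Bigl(\frac1{d_j}\sum_{e\in E_j}\e^{-y_e}\Bigr).
\]
The Gibbs variational principle states that $s_j(y)=\min_{\xi\in\Delta_j}\{R_j(\xi)+\ip{y_j}\xi\}$. The function $s_j$ is nondecreasing, $s_j(0)=0$, and $s_j(y)\le\min_{e\in E_j}y_e+\ln d$.

\section{Dichotomy for Recourse}

We now state the classification precisely and then prove its two parts.

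\begin{theorem}[Dichotomy for the recourse of online fractional allocation]\label{thm:dichotomy}
Every resource language $\Gamma$ falls into exactly one of two cases.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item Every member of $\Gamma$ has the substitutes property, and a deterministic online algorithm has recourse $O(n\log^3n+n\log n\log d)$ on every feasible instance of $\Alloc(\Gamma)$.
\item Some member of $\Gamma$ lacks the substitutes property, and for infinitely many $n$ the following holds. For every randomized online algorithm there is a feasible instance of $\Alloc(\Gamma)$, with $n$ clients and $d=2$, on which its expected recourse is $\Omega_\Gamma(n^{3/2}/\log^{7/2}n)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of the Upper Bound}

By Lemma~\ref{lem:language}, part~(i) is a consequence of the next theorem.

\begin{theorem}[Upper bound for substitutes]\label{thm:upper}
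There is a deterministic online algorithm with recourse $O(n\log^3n+n\log n\log d)$ on every feasible instance whose polytope $P$ has the substitutes property. For $\varepsilon\in(0,1]$, if the outputs may lie in $(1+\varepsilon)P$, then recourse $O(n\log n\log(nd/\varepsilon))$ is achievable. The implied constants are absolute.
\end{theorem}

Fix such an instance and write $h=h_P$.

\subsubsection{Capping a Client}

Suppose that each client $i$ has a capped simplex $K_i$. We say that $x\in P$ \emph{serves} a set of clients if $x_i\in K_i$ for every $i$ in the set. Given a set $B$ of clients and $j\in B$, a \emph{largest bundle for $j$ within $B$} is a vector $x_j$ that maximizes $\|x_j\|_1$ over all $x\in P$ serving $B\setminus\{j\}$.

The next lemma shows that such a bundle is a safe cap, whatever the clients outside $B$ may demand.

\begin{lemma}[Safe caps]\label{lem:cap}
Let $j\in B$ with $K_j=\Delta_j$, and let $b$ be a largest bundle for $j$ within $B$. Let $C$ be a set of clients disjoint from $B$, with arbitrary capped simplices. If some point of $P$ serves $B\cup C$, then some $x\in P$ serves $B\cup C$ and has $x_j\le b$.
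\end{lemma}

\begin{proof}
Put $B'=B\setminus\{j\}$. Let $X$ be the set of vectors $x_j$ over all $x\in P$ serving $B'$, and let $X'$ be the corresponding set for $B'\cup C$. Both are packing polytopes. Because $P$ is down-closed, the condition $x_i\in K_i$ may be relaxed to $x_i\ge\xi_i$ for some $\xi_i\in K_i$. Dualizing these inequalities shows that, for $u\in\R^{E_j}_{\ge0}$,
\[
h_X(u)=\min_{y\ge0,\ y_j=u}\Bigl\{h(y)-\sum_{i\in B'}\mu_i(y)\Bigr\},
\qquad
h_{X'}(u)=\min_{y\ge0,\ y_j=u}\Bigl\{h(y)-\sum_{i\in B'\cup C}\mu_i(y)\Bigr\}.
\]

Let $0\le u\le\one$. Choose $y$ attaining $h_{X'}(u)$ and $w$ attaining $h_X(\one)$. Then $y\vee w$ is a candidate for $h_{X'}(\one)$, and $y\wedge w$ is a candidate for $h_X(u)$. Submodularity of $h$, supermodularity of $\mu_i$ for $i\in B'$, and monotonicity of $\mu_i$ for $i\in C$ give
\[
h_{X'}(\one)+h_X(u)\le h_{X'}(u)+h_X(\one).
\]
Since $\ip\one b=h_X(\one)$ and $\ip ub\le h_X(u)$, it follows that $h_{X'}(u)+\ip{\one-u}b\ge h_{X'}(\one)\ge1$. By linear programming duality,
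\[
\max\{\|\xi\|_1:\xi\in X',\ \xi\le b\}=\min_{0\le u\le\one}\bigl\{h_{X'}(u)+\ip{\one-u}b\bigr\}\ge1 .
\]
Scaling a maximizer down to mass $1$ proves the lemma.
\end{proof}

\subsubsection{The Algorithm}

We use the parameters
\[
G\defeq2\lceil\log_2n\rceil+2,\qquad
\lambda_k\defeq1+\frac kG\quad(0\le k\le G),\qquad
S\defeq n^2(3+\ln d),\qquad
U_i\defeq Sn^{2i}\quad(i\ge0).
\]
Note that $U_0\ge2G$.

The algorithm maintains an allocation $x$, a record vector $z\in\R_{\ge0}^E$, and a capped simplex $K_j$ for each client. Initially $x=z=0$ and every client is \emph{uncapped}, with $K_j=\Delta_j$. An uncapped client that has arrived is \emph{light} if $\mu_j(z)<2G$ and \emph{heavy} otherwise. All price vectors used by the algorithm vanish on unrevealed options, so each client is light when it arrives.

\begin{definition}[Algorithm for substitutes]\label{def:alg}
Round $t$ consists of the following steps. In steps (1)--(3), the words light and heavy refer to the start of the round.
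\begin{enumerate}[label=(\arabic*),leftmargin=2.2em]
\item \textbf{Move.} For $j\le t$ and $\xi\in K_j$, let
\[
f_j(\xi)\defeq
\begin{cases}
R_j(\xi)&\text{if }j=t,\\
\|\xi-x_j\|_1+R_j(\xi)&\text{if $j<t$ is light},\\
\|\xi-x_j\|_1&\text{if $j$ is heavy},\\
0&\text{if $j$ is capped}.
\end{cases}
\]
Let $x'\in P$ minimize $\sum_{j\le t}f_j(x'_j)$ among the points that serve $\{1,\dots,t\}$ and vanish on unrevealed options. Let $F$ be the minimum value. Put $\gamma_t\defeq F-\sum_{j<t}f_j(x_j)$, and then replace $x$ by $x'$.

\item \textbf{Find dual prices.} Let $\varphi_j(y)\defeq\min_{\xi\in K_j}\{f_j(\xi)+\ip{y_j}\xi\}$. If $\gamma_t\le0$, set $y=0$. Otherwise choose $y\ge0$ with
\begin{equation}\label{eq:dual}
\sum_{j\le t}\varphi_j(y)-h(y)\ge F-1 .
\end{equation}

\item \textbf{Update the record.} Let $N_k$ be the number of heavy clients with $\mu_j(y)\ge\lambda_k\mu_j(z)$. Choose $k\in\{1,\dots,G-1\}$ with $N_{k-1}\le2N_{k+1}$, and replace $z$ by $z\vee(y/\lambda_k)$.

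\item \textbf{Cap.} Let $A_i$ denote the current set of uncapped clients with $\mu_j(z)\ge U_i$. While some $i\ge0$ has $A_{i+1}\ne\varnothing$ and $|A_i|\le2|A_{i+1}|$, perform the following \emph{capping event}. Let $B$ consist of $A_i$ and all capped clients. For each $j\in A_{i+1}$ in turn, compute a largest bundle $b$ for $j$ within $B$, set $K_j=\{\xi\in\Delta_j:\xi\le b\}$, and call $j$ \emph{capped}. Then move to an allocation that serves $\{1,\dots,t\}$ and agrees with $x$ on all clients outside $B$.
\end{enumerate}
The output $x^t$ is the allocation at the end of the round.
\end{definition}

\begin{lemma}\label{lem:defined}
Every step of Definition~\ref{def:alg} can be carried out. At all times, some point of $P$ serves all $n$ clients.
\end{lemma}

\begin{proof}
The second assertion holds initially because the instance is feasible. Each new cap preserves it by Lemma~\ref{lem:cap}, applied with $C$ the set of all clients outside $B$, including those yet to arrive. In particular, the program in step~(1) is feasible.

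The allocation required in step~(4) also exists by Lemma~\ref{lem:cap}. For each new cap, apply it with $C$ the set of arrived clients outside $B$, giving each $i\in C$ the capped simplex $\{x_i\}$.

For step~(2), write the program of step~(1) as a minimization over $\xi\in\prod_{j\le t}K_j$ and $x''\in P$ subject to $\xi\le x''$. The domain is compact and convex, and the objective is continuous and convex. The minimax theorem therefore gives $F=\sup_{y\ge0}\{\sum_{j\le t}\varphi_j(y)-h(y)\}$.

For step~(3), suppose that no $k$ qualifies. Then $N_{G-2}>2N_G\ge0$, and
\[
n\ge N_0>2N_2>\dots>2^{G/2-1}N_{G-2}\ge n,
\]
a contradiction.
\end{proof}

\subsubsection{Analysis of the Recourse}

The \emph{slack} of the record is
\[
\sigma\defeq h(z)-\sum_{j=1}^n\mu_j(z).
\]
It is initially zero, and Lemma~\ref{lem:defined} shows that it is always nonnegative. Capping a client cannot decrease $\mu_j$, so it cannot increase $\sigma$.

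Fix a round $t$. Let $z,z'$ be the record, and $\sigma,\sigma'$ the slack, just before and just after step~(3). Write $\lambda=\lambda_k$, so that $y\vee\lambda z=\lambda z'$. The \emph{loss} of a client $j\le t$ in this round is
\[
\ell_{j,t}\defeq\Bigl(\varphi_j(y)-\varphi_j(y\wedge\lambda z)-\mu_j(\lambda z')+\mu_j(\lambda z)\Bigr)^+ .
\]

\begin{lemma}[The slack pays for a round]\label{lem:slack}
In every round, $\sigma'-\sigma\le1+\sum_{j\le t}\ell_{j,t}-\gamma_t^+/2$.
\end{lemma}

\begin{proof}
If $\gamma_t\le0$, then $z'=z$ and the claim is trivial. Otherwise let $w=y\wedge\lambda z$, and let $x$ be the allocation at the start of the round. We have $\varphi_j(w)\le f_j(x_j)+\ip{w_j}{x_j}$ for $j<t$. Also $\varphi_t(w)=0$, because $z$ vanishes on $E_t$. Hence
\[
\sum_{j\le t}\varphi_j(w)-h(w)\le\sum_{j<t}f_j(x_j).
\]
Subtract this from~\eqref{eq:dual}, and use the submodular inequality $h(y)-h(w)\ge h(\lambda z')-h(\lambda z)$. This yields
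\[
\gamma_t-1\le\sum_{j\le t}\bigl(\varphi_j(y)-\varphi_j(w)\bigr)-h(\lambda z')+h(\lambda z)
\le\sum_{j\le t}\ell_{j,t}-\lambda(\sigma'-\sigma),
\]
where the last step uses the homogeneity of $h$ and $\mu_j$. The claim follows from $1\le\lambda\le2$.
\end{proof}

\begin{lemma}[Losses in one round]\label{lem:loss}
In round $t$, the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item The loss $\ell_{j,t}$ is $0$ if $j$ is capped, at most $2$ if $j$ is heavy, and at most $2+\ln d$ if $j$ is light.
\item If $j$ is heavy and $\mu_j(y)<\lambda_{k-1}\mu_j(z)$, then $\ell_{j,t}=0$.
\item If $j$ is light, then $\ell_{j,t}\le\e^2\bigl(s_j(\lambda z')-s_j(\lambda z)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Again let $w=y\wedge\lambda z$. We have $\varphi_j(y)\le\mu_j(y)+\max f_j$ and $\varphi_j(w)\ge\mu_j(w)$. Supermodularity gives $\mu_j(y)+\mu_j(\lambda z)\le\mu_j(w)+\mu_j(\lambda z')$. Thus $\ell_{j,t}\le\max f_j$, which is~(i).

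For the other two parts we use $\ell_{j,t}\le\varphi_j(y)-\varphi_j(w)$, which holds because $\mu_j$ and $\varphi_j$ are nondecreasing. Let $x$ be the allocation at the start of the round.

For a heavy client, moving a unit of mass to a cheapest option adds $2$ to $f_j$. Therefore
\[
\varphi_j(y)=\sum_{e\in E_j}x_e\min\{y_e,\ \mu_j(y)+2\}.
\]
Under the hypothesis of~(ii), $\mu_j(y)+2\le\lambda_{k-1}\mu_j(z)+\mu_j(z)/G=\lambda\mu_j(z)$. So every coordinate of $\lambda z_j$ is at least $\mu_j(y)+2$, and the displayed formula takes the same value at $w$ as at $y$.

For~(iii), first suppose that $j<t$. Write $\|\xi-x_j\|_1=\max_c\ip c{\xi-x_j}$, where $c$ ranges over $[-1,1]^{E_j}$. The minimax theorem gives
\[
\varphi_j(y)=\max_c\bigl\{s_j(y+c)-\ip c{x_j}\bigr\}.
\]
Let $c$ attain this maximum. If $j=t$, then $\varphi_j=s_j$ and we take $c=0$. In both cases $\varphi_j(y)-\varphi_j(w)\le s_j(y+c)-s_j(w+c)$. For $e\in E_j$, put
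\[
a_e\defeq\e^{-w_e}-\e^{-y_e}=\e^{-\lambda z_e}-\e^{-\lambda z'_e}\ge0 .
\]
Using $y\le\lambda z'$ and then Bernoulli's inequality,
\[
s_j(y+c)-s_j(w+c)
=\ln\Bigl(1+\frac{\sum_ea_e\e^{-c_e}}{\sum_e\e^{-y_e-c_e}}\Bigr)
\le\ln\Bigl(1+\frac{\e^2\sum_ea_e}{\sum_e\e^{-\lambda z'_e}}\Bigr)
\le\e^2\ln\Bigl(1+\frac{\sum_ea_e}{\sum_e\e^{-\lambda z'_e}}\Bigr).
\]
The last logarithm equals $s_j(\lambda z')-s_j(\lambda z)$.
\end{proof}

Lemmas~\ref{lem:slack} and~\ref{lem:loss}(i) imply that, at all times,
\begin{equation}\label{eq:S}
\sigma\le n\bigl(1+n(2+\ln d)\bigr)\le S .
\end{equation}

\begin{lemma}[Effect of capping]\label{lem:effect}
At the start of every round, each uncapped client has $\mu_j(z)<U^*\defeq U_{\lceil\log_2n\rceil}$. The movement in all capping events, together with the movement of capped clients in step~(1), totals at most $8n$.
\end{lemma}

\begin{proof}
When step~(4) ends, $A_{i+1}\ne\varnothing$ implies $|A_i|>2|A_{i+1}|$. If $A_i\ne\varnothing$ for some $i\ge1$, then $n\ge|A_0|>2^i$. This proves the first assertion.

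Consider a capping event at level $i$, and a client $j\in A_{i+1}$ just before it receives its cap $b$. Some point of $P$ gives $b$ to $j$ and serves $B\setminus\{j\}$, so
\[
h(z)\ge\|b\|_1\,\mu_j(z)+\sum_{j'\in B\setminus\{j\}}\mu_{j'}(z).
\]
Each client outside $B$ has price less than $U_i$. By~\eqref{eq:S},
\[
(\|b\|_1-1)\mu_j(z)\le\sigma+\sum_{j'\notin B}\mu_{j'}(z)\le S+(n-1)U_i\le nU_i .
\]
Since $\mu_j(z)\ge n^2U_i$, we get $\|b\|_1\le1+1/n$. Every point of the new $K_j$ is thus within $\ell_1$ distance $1/n$ of $b$, and any two such points are within $2/n$ of each other.

Consequently, the previously capped clients move by at most $2$ in total in each execution of step~(1) and in each capping event. There are at most $n$ of each. The other clients that move in a capping event belong to $A_i$, and they move by at most $2|A_i|\le4|A_{i+1}|$. Each client is capped only once, so these terms sum to at most $4n$.
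\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first reduce the recourse to the losses. The number $\gamma_t$ equals the movement of the uncapped clients $j<t$ in step~(1), plus the changes in $R_j$ of the light clients, where the previous value of $R_t$ is taken to be $0$. A client is light during an interval of rounds that begins with its arrival. No capping event moves it while it is light, since $U_0\ge2G$. Its changes in $R_j$ therefore telescope to a nonnegative number. Adding one unit for each arrival and using Lemma~\ref{lem:effect}, the recourse is at most $9n+\sum_t\gamma_t^+$.

Now sum Lemma~\ref{lem:slack} over all rounds. The slack starts at zero, ends nonnegative, and does not increase under capping. Hence
\[
\sum_t\gamma_t^+\le2n+2\sum_t\sum_{j\le t}\ell_{j,t}.
\]

We next bound the losses of light clients. Fix $j$ and a value $\lambda\in\{\lambda_1,\dots,\lambda_{G-1}\}$. Consider the rounds that use this value and after which $j$ is still light. The quantity $s_j(\lambda z)$ is nondecreasing in time, and it lies in $[0,4G+\ln d]$ while $j$ is light. By Lemma~\ref{lem:loss}(iii), these rounds contribute at most $\e^2(4G+\ln d)$. The round in which $j$ stops being light contributes at most $2+\ln d$. Summing over $\lambda$ and $j$ gives $O(n\log n\log(nd))$.

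We turn to heavy clients. By Lemma~\ref{lem:loss}(i) and~(ii), their total loss in a round is at most $2N_{k-1}\le4N_{k+1}$. A client counted by $N_{k+1}$ satisfies
\[
\mu_j(z')\ge\frac{\mu_j(y)}{\lambda_k}\ge\frac{\lambda_{k+1}}{\lambda_k}\mu_j(z)\ge\Bigl(1+\frac1{2G}\Bigr)\mu_j(z).
\]
At the start of such a round we have $2G\le\mu_j(z)<U^*$, so each client is counted in $O(G\log U^*)$ rounds. Since $\log U^*=O(\log^2n+\log d)$, heavy clients contribute $O(n\log^3n+n\log n\log d)$. This proves the first bound.

For the second bound, run the algorithm on $(1+\varepsilon)P$ and omit step~(4). The original instance is feasible, so $h_P(z)\ge\sum_j\mu_j(z)$. The slack then satisfies
\[
S\ge\sigma=(1+\varepsilon)h_P(z)-\sum_j\mu_j(z)\ge\varepsilon\sum_j\mu_j(z).
\]
Thus no price exceeds $S/\varepsilon$, and the argument above applies with $2S/\varepsilon$ in place of $U^*$.
\end{proof}

\subsection{Proof of the Lower Bound}

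Fix a packing polytope $Q\subseteq\R^k_{\ge0}$ in $\Gamma$ that lacks the substitutes property. We first turn $Q$ into a gadget that averages two prices, and then assemble these gadgets into a hard instance.

\subsubsection{An Averaging Gadget}

The following lemma is one direction of the correspondence between support functions and edge directions studied in~\cite{FMTK04}. We include a proof.

\begin{lemma}[A complementary edge]\label{lem:edge}
There is $y\in\R^k_{>0}$ whose maximizers over $Q$ form an edge $\{q+\tau g:|\tau|\le1\}$ such that $g$ has two positive coordinates.
\end{lemma}

\begin{proof}
Suppose not, and fix distinct coordinates $a,b$. The vectors with more than one maximizer lie in finitely many hyperplanes. Those whose maximizers form a face of dimension at least $2$ lie in finitely many subspaces of codimension at least $2$. For almost every $y>0$, the ray $\{y+\theta\one_b:\theta\ge0\}$ avoids these subspaces and meets the hyperplanes in finitely many points.

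Along such a ray, the maximizing vertex changes only by crossing an edge from a vertex $v$ to a vertex $v'$ with $v'_b>v_b$. Our assumption gives $v'_a\le v_a$. So the partial derivative $\partial_ah_Q$, which is the $a$th coordinate of the maximizer, is nonincreasing along the ray. Integrating in direction $a$ and using continuity, we find that $h_Q(y+\theta\one_a)-h_Q(y)$ is nonincreasing in $y_b$ for all $y\ge0$ and $\theta\ge0$.

Given $y,z\ge0$, pass from $y\wedge z$ to $y$, and from $z$ to $y\vee z$, by raising the same coordinates one at a time. Each increment of $h_Q$ on the second path is at most the corresponding increment on the first. Hence $h_Q$ is submodular, a contradiction.
\end{proof}

Fix $y,q,g$ as in Lemma~\ref{lem:edge}, with $g_1,g_2>0$. Both ends of the edge are nonnegative, so $|g_i|\le q_i$ for all $i$. Since $Q$ has finitely many vertices, there is $\eta>0$ such that
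\begin{equation}\label{eq:cone}
\ip{y'}g=0\ \text{ and }\ |y'_i/y_i-1|\le\eta\ \text{ for all }i
\quad\Longrightarrow\quad h_Q(y')=\ip{y'}q .
\end{equation}

A machine of any positive capacity can be built from a copy of $Q$ by using only port $1$ and rescaling the sizes. In the \emph{reference allocation}, each client with two options splits its unit evenly, and clients with one option are absent. The \emph{excess} of a machine is its load minus its reference load. We specify each capacity through the largest excess it allows.

\begin{lemma}[Averaging gadget]\label{lem:gadget}
Let $\kappa\ge1$ and $D>0$, and let $A,B,C$ be distinct machines. There is a gadget, consisting of $O_Q(\kappa)$ clients with two options each and some private resources, with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item For every $|\tau|\le D$, some allocation of its clients respects the private resources and contributes excess $(\tau/2,\tau/2,-\tau)$ to $(A,B,C)$.
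\item If an allocation of its clients respects the private resources and contributes excess $(a,b,c)$, then
\[
\pi_Aa+\pi_Bb+\frac{\pi_A+\pi_B}2\,c\ge0
\qquad\text{whenever }\pi_A,\pi_B>0\text{ and }\frac1\kappa\le\frac{\pi_A}{\pi_B}\le\kappa .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\defeq y_1g_1/(y_1g_1+y_2g_2)\in(0,1)$, and let $\Lambda>0$ be a large number. We begin with a \emph{basic gadget} on three machines $M_1,M_2,M_3$. Put $m(i)=\min\{i,3\}$. Take a private copy of $Q$. For each port $i$ with $q_i>0$, add a client that has one option of size $2q_i$ at this port and one option of size $2\Lambda y_iq_i$ on machine $M_{m(i)}$. If the load vector of the copy of $Q$ is $q+\delta$, then the client of port $i$ contributes excess $-\Lambda y_i\delta_i$ to $M_{m(i)}$.

Every $\delta=\tau g$ with $|\tau|\le1$ is attainable. Since $\ip yg=0$, the basic gadget can contribute any multiple of $(\theta,1-\theta,-1)$ up to a magnitude proportional to $\Lambda$.

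Conversely, suppose that positive prices $\pi_1,\pi_2,\pi_3$ satisfy
\begin{equation}\label{eq:admissible}
\pi_3=\theta\pi_1+(1-\theta)\pi_2,\qquad |\pi_1-\pi_3|\le\eta\pi_3,\qquad|\pi_2-\pi_3|\le\eta\pi_3 .
\end{equation}
Then the vector $y'_i=y_i\pi_{m(i)}/\pi_3$ satisfies the hypothesis of~\eqref{eq:cone}. Whenever $q+\delta\in Q$, the contributed excess therefore has value $-\Lambda\pi_3\ip{y'}\delta\ge0$ at these prices.

Now let $r$ be the smallest even integer with $r\ge\kappa/\eta$. Choose points $0=t_0<t_1<\dots<t_{2r}=1$ whose gaps alternate between $\theta/r$ and $(1-\theta)/r$. Then $t_r=1/2$. Associate the machines $A,C,B$ with $t_0,t_r,t_{2r}$, and associate a private machine allowing excess $0$ with every other point. For $0<i<2r$ we have $t_i=\theta t_{i'}+(1-\theta)t_{i''}$, where $(i',i'')$ is a suitable ordering of $i-1$ and $i+1$. Place a basic gadget on the machines of $t_{i'},t_{i''},t_i$.

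The $2r-1$ excess vectors $(\theta,1-\theta,-1)$ of these basic gadgets are linearly independent in $\R^{2r+1}$, and they are orthogonal to $\one$ and to $(t_i)_i$. Hence they span all vectors with these two orthogonality properties. One such vector has entries $1/2,1/2,-1$ at $A,B,C$ and $0$ elsewhere. This proves~(i) once $\Lambda$ is large enough.

For~(ii), give the machine of $t_i$ the price $(1-t_i)\pi_A+t_i\pi_B$. Consecutive prices differ by at most $|\pi_A-\pi_B|/r\le\eta\min\{\pi_A,\pi_B\}$, so~\eqref{eq:admissible} holds at every basic gadget. The total value of the excess is thus nonnegative. The private machines have nonpositive excess, and discarding their terms gives~(ii).
\end{proof}

\subsubsection{Construction of the Hard Instance}

Let $L\ge1$, $N=2^L$, and $D=\sqrt{2N\ln(8N)}$. For $u,v\in\{0,1\}^L$, let $W_{uv}=(-1)^{\sum_iu_iv_i}$. The matrix $W$ is symmetric and $W^2=NI$. Write $u^{l\to0}$ and $u^{l\to1}$ for $u$ with its $l$th bit set to $0$ and $1$.

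\begin{definition}[Butterfly instance]\label{def:hard}
For signs $\xi\in\{\pm1\}^{\{0,1\}^L}$, the instance $\mathcal I_\xi$ is defined as follows.
\begin{itemize}
\item \textbf{Machines:} There is a machine $(l,u,s)$ for all $0\le l\le L$, $u\in\{0,1\}^L$, and $s\in\{\pm1\}$. It allows excess $1$ if $l=0$, and excess $0$ otherwise.
\item \textbf{Gadgets:} For each machine $C=(l,u,s)$ with $l\ge1$, place the gadget of Lemma~\ref{lem:gadget}, with $\kappa=6(L+1)$, on
\[
A=(l-1,\,u^{l\to0},\,s),\qquad B=\bigl(l-1,\,u^{l\to1},\,(-1)^{u_l}s\bigr),\qquad C .
\]
\item \textbf{Variable clients:} For each $u$, a client has options of size $2D$ on $(L,u,+1)$ and $(L,u,-1)$.
\item \textbf{Requests:} For each $v$, a client has a single option of size $2$ on $(0,v,\xi_v)$.
\end{itemize}
The requests arrive last, in a fixed order. Nothing else depends on $\xi$.
\end{definition}

The number of clients satisfies $N\le n=O_Q(NL^2)$. We describe the allocation of the variable clients by $w\in[-1,1]^{\{0,1\}^L}$, where client $u$ puts mass $(1+sw_u)/2$ on $(L,u,s)$. It contributes excess $sDw_u$ to that machine. Changing $w$ to $w'$ costs recourse $\|w-w'\|_1$.

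Prices on layer $0$ extend to all layers if, in each gadget, the price of $C$ is the average of the prices of $A$ and $B$. By induction on $l$, the extension is
\begin{equation}\label{eq:extension}
\pi(l,u,s)=2^{-l}\sum_{v:\ v_i=u_i\text{ for all }i>l}\pi\bigl(0,\,v,\,(-1)^{\sum_{i\le l}u_iv_i}s\bigr).
\end{equation}

\begin{lemma}[Properties of the instance $\mathcal I_\xi$]\label{lem:hard}
The following hold.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item If $\|W\xi\|_\infty\le D$, then $\mathcal I_\xi$ is feasible.
\item Once request $v$ has arrived, every feasible allocation has $\xi_v(Ww)_v\le-N/(2D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), set $w=-W\xi/D$. For $l=L,\dots,1$, use Lemma~\ref{lem:gadget}(i) to pass the excess of each machine in layer $l$ to its two machines in layer $l-1$, half to each. Every machine below layer $L$ receives two such halves, so all amounts passed are at most $D$ in absolute value. This operation is the transpose of~\eqref{eq:extension}. It leaves no excess in layers $1,\dots,L$, and on $(0,v,s)$ it leaves
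\[
\frac1N\sum_u sW_{uv}Dw_u=\frac{sD}N(Ww)_v=-s\xi_v .
\]
After the requests are added, every machine in layer $0$ has excess exactly $1$.

For~(ii), let $\delta=1/(4(L+1))$. Put $\beta(v)=\delta$. For $v'\ne v$, put $\beta(v')=\delta2^{1-i}$, where $i$ is the last position at which $v'$ and $v$ differ. Give layer $0$ the prices
\[
\pi(0,v',s)=
\begin{cases}
\beta(v')+1&\text{if }(v',s)=(v,\xi_v),\\
\beta(v')&\text{otherwise},
\end{cases}
\]
and extend them by~\eqref{eq:extension}. For each $i$ there are $2^{i-1}$ strings $v'$ with last difference at $i$. Hence the prices in layer $0$ sum to $1+2\delta(L+1)=3/2$.

We check the price ratio at the gadget of $(l,u,s)$. If $u$ and $v$ differ at a position after $l$, then $\pi_A=\pi_B$. Otherwise, one of $2^{l-1}\pi_A$ and $2^{l-1}\pi_B$ equals $\delta$, and the other lies in $[\delta,3/2]$. The ratio is thus at most $3/(2\delta)=\kappa$.

Multiply the excess constraint of each machine $(l,u,s)$ by its price, and sum. The right-hand side is $3/2$. On the left, every gadget contributes a nonnegative amount by Lemma~\ref{lem:gadget}(ii). Request $v$ contributes at least $2$, and the other requests contribute nonnegative amounts. Finally, \eqref{eq:extension} gives $\pi(L,u,+1)-\pi(L,u,-1)=\xi_vW_{uv}/N$, so the variable clients contribute $(D/N)\xi_v(Ww)_v$. Therefore $(D/N)\xi_v(Ww)_v\le-1/2$.
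\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}\textup{(ii)}]
Fix a randomized online algorithm, and let it behave arbitrarily once its input becomes infeasible. Choose $\xi$ uniformly at random, and call it \emph{good} if $\|W\xi\|_\infty\le D$. By Hoeffding's inequality and a union bound, $\xi$ fails to be good with probability at most $2N\e^{-D^2/(2N)}=1/4$.

Let $w$ describe the algorithm's allocation just before request $v$. It is independent of $\xi_v$, so $\xi_v(Ww)_v\ge0$ with probability at least $1/2$. With probability at least $1/4$, this happens and $\xi$ is good. In that event, Lemma~\ref{lem:hard} forces $(Ww)_v$ to change by at least $N/(2D)$. The entries of $W$ are $\pm1$, so the recourse in this round is at least $N/(2D)$.

Summing over $v$, we find a good $\xi$ for which the expected recourse is at least
\[
\frac{N^2}{8D}=\Omega\Bigl(\frac{N^{3/2}}{\sqrt L}\Bigr)=\Omega_Q\Bigl(\frac{n^{3/2}}{\log^{7/2}n}\Bigr).
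\]
The instance $\mathcal I_\xi$ is feasible, uses only resources of type $Q$, and has at most two options per client.
\end{proof}

\subsection{Two Complementary Bounds}\label{sec:tight}

The first bound is a standard strong-convexity argument. It shows that the exponent in Theorem~\ref{thm:dichotomy}(ii) cannot be raised.

\begin{proposition}
There is a deterministic online algorithm with recourse at most $n+n^{3/2}\sqrt{\ln d}$ on every feasible instance.
\end{proposition}

\begin{proof}
Let $x^t$ minimize $\sum_{j\le t}R_j(x_j)$ over the valid outputs of round $t$, and let $V_t\in[0,n\ln d]$ be the minimum. Deleting client $t$ from $x^t$ gives a valid output for round $t-1$. By Pinsker's inequality, $R_j$ is $1$-strongly convex with respect to the $\ell_1$ norm. Hence
\[
\frac12\sum_{j<t}\|x_j^t-x_j^{t-1}\|_1^2\le V_t-V_{t-1}.
\]
Sum over $t$, and apply the Cauchy--Schwarz inequality to the at most $n^2/2$ pairs $j<t$.
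\end{proof}

The second bound shows that the number of options must enter Theorem~\ref{thm:upper}.

\begin{proposition}\label{prop:logd}
Let $n$ be even and $d=2^r$ with $1\le r\le n/2$. On unrelated machines, every randomized online algorithm has expected recourse at least $nr/4$ on some feasible instance with at most $n$ clients and at most $d$ options per client.
\end{proposition}

\begin{proof}
Take $d$ machines of capacity $1$, and $n/2$ small clients that have size $2/n$ on every machine. Initially all machines are \emph{open}. Repeat the following $r$ times. Split the open machines into two halves of $m$ machines each, and choose one half at random. Add a client whose options are the machines of this half, each with size $m$, and close them.

The new client must fill its machines completely. Just before it arrives, they hold an expected mass of $n/4$ from the small clients, all of which must move. The last open machine can hold all small clients, so the instance is feasible.
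\end{proof}

\section{Conclusions and Open Problems}

We have classified resource languages by the recourse needed to keep a fractional allocation exactly feasible. When each client has polynomially many options, the amortized recourse is polylogarithmic if every resource type has the substitutes property, and it is $n^{1/2\pm o(1)}$ otherwise. In particular, the matroid constraint of~\cite{BGHKS24} can be replaced by any polytope with the substitutes property, and in our model no further resource type can be added.

Several questions remain.
\begin{itemize}
\item For $d=n$, the optimal amortized recourse under substitutes lies between $\Omega(\log n)$ and $O(\log^3n)$. Where does it lie? One logarithmic factor in our bound comes only from the batching of caps.
\item Our lower bound uses arbitrary sizes. How does the classification change if all sizes must equal $1$?
\item On unrelated machines, can the exact fractional solution be rounded online, with polylogarithmic recourse, so that each machine is overloaded by at most one job?
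\item Can the algorithm be implemented in strongly polynomial time for the polytopes~\eqref{eq:scaled}?
\end{itemize}

\end{document}
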